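\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\def\Remarks{\medskip\noindent{\bf Remarks: }}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\var}{\varepsilon}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\step}[1]{\smallskip\noindent{\bf #1}\\}

\begin{document}

\title[The two-dimensional Fermi gas with large data]
{Lower bounds, global solutions and exponential relaxation for the
two-dimensional Boltzmann--Fermi--Dirac equation with large data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the spatially inhomogeneous Boltzmann equation for fermions with
contact interaction on the two-dimensional torus. We prove that every initial
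datum which obeys the exclusion principle and decays rapidly in velocity
generates a unique global solution. If the datum is not an indicator function,
the solution satisfies weighted bounds uniformly in time, eventually lies above a
Gaussian and stays away from saturation, and converges exponentially fast to the
Fermi--Dirac state with the same mass, momentum and energy. We assume no
smallness, symmetry, regularity or high temperature, and no {\it a priori} bound
on the solution. The large time analysis rests on lower bounds along
characteristics, for particles and for holes, which are used to produce the
upper bounds.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper deals with the Cauchy problem and the trend to equilibrium, for data
of arbitrary size, for a Boltzmann equation in two space dimensions. We first
describe the model and what is known about it.

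\subsection{Motivation}

A dilute gas of fermions is described by the equation of Nordheim, Uehling and
Uhlenbeck \cite{No,UU}. In a periodic box of the plane it reads
\begin{equation}\label{eq:BFD}
\partial_t f+v\cdot\nabla_x f=Q(f),\qquad x\in\T^2=\R^2/\mathbb Z^2,\quad v\in\R^2,
\end{equation}
where the occupation number $f$ satisfies $0\le f\le1$ and
\[
Q(f)=\int_{\R^2}\int_{\mathbb S^1}
\big[f'f'_*(1-f)(1-f_*)-ff_*(1-f')(1-f'_*)\big]\,d\omega\,dv_* .
\]
Here $d\omega$ is the uniform probability measure, and $f_*,f',f'_*$ are the
values of $f$ at
\[
v_*,\qquad v'=v-((v-v_*)\cdot\omega)\omega,\qquad v'_*=v_*+((v-v_*)\cdot\omega)\omega .
\]
The collision kernel is constant. This is what Fermi's golden rule gives for a
contact interaction in the plane; in dimension three the same rule gives the
hard sphere kernel. The coupling constant and the side of the box have been set
to $1$ by rescaling $t,x,v$. The equilibria of positive entropy are the
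Fermi--Dirac states
\begin{equation}\label{eq:FD}
F(v)=\big(1+e^{\beta|v-\bar u|^2-\gamma}\big)^{-1},\qquad \beta>0,\ \bar u\in\R^2,\ \gamma\in\R .
\end{equation}

A basic question on equations of Boltzmann type is whether large data generate
unique global solutions, and whether these converge to the equilibrium selected
by the conservation laws. For the classical equation, DiPerna and Lions
\cite{DL} constructed renormalized solutions, and Desvillettes and Villani
\cite{DV} proved almost exponential convergence under uniform {\it a priori}
bounds; see \cite{HJKLP} for a recent account. Global well-posedness for hard
spheres with large data depending on one space variable was recently obtained by
Zhu \cite{Zhu}.

For fermions the bound $f\le1$ helps, but it does not control the density.
Dolbeault \cite{Do} proved global existence and uniqueness for kernels which are
integrable in the relative velocity, an assumption which makes the collision
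frequency bounded and excludes \eqref{eq:BFD}. Without it, global weak solutions
were constructed by Lions \cite{Li} and Lu \cite{Lu}, with no uniqueness
statement. Unique global solutions are known near equilibrium and near vacuum
\cite{OW}. In the spatially homogeneous case in dimension three, strong
convergence to equilibrium is due to Lu and Wennberg \cite{LW} at high
temperature and to Liu and Lu \cite{LL} in general. Borsoni and Lods \cite{BL}
obtained algebraic rates for a small quantum parameter, and An and Park
\cite{AP} obtained Gaussian lower bounds. We know of no result giving
well-posedness, or a rate of convergence, for general large data in more than
one space dimension with a non-integrable kernel.

Our starting point is the theory of lower bounds of Carleman \cite{Ca},
Pulvirenti and Wennberg \cite{PW} and Mouhot \cite{Mo}. In \cite{Mo} the gain
term creates a lower bound on a ball of velocities (the ``upheaval''), and then
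enlarges this ball by a factor close to $\sqrt2$ infinitely many times in a
finite time (the ``spreading''). Both steps are performed along the
characteristics, under assumed bounds on the local mass, energy and entropy. We
shall run this argument before such bounds are known, and deduce them from it.

\subsection{Statement of the results}

We write $\jb v=\sqrt{1+|v|^2}$ and $\|f\|_k=\sup_{x,v}\jb v^k|f|$. The initial
datum is a Borel function such that
\begin{equation}\label{eq:hyp}
0\le f_0\le1,\qquad \|f_0\|_k<+\infty\quad\text{for all }k\ge0 .
\end{equation}
Mild solutions are defined in Definition~\ref{def:sol}.

\begin{theorem}\label{th:global}
Under assumption \eqref{eq:hyp}, equation \eqref{eq:BFD} has a unique mild
solution on $[0,+\infty)$ with datum $f_0$. It conserves mass, momentum and
energy, and $\|f(t)\|_k$ is locally bounded in time for every $k$.
\end{theorem}

The other two theorems concern data of positive entropy, that is
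\begin{equation}\label{eq:pos}
\text{the set }\{0<f_0<1\}\text{ has positive measure.}
\end{equation}

\begin{theorem}\label{th:lower}
Assume \eqref{eq:hyp} and \eqref{eq:pos}. Then $\sup_{t\ge0}\|f(t)\|_k<+\infty$
for every $k$, and there are $T,c,A>0$ such that
\[
\forall\,t\ge T,\ \forall\,x\in\T^2,\ \forall\,v\in\R^2,\qquad
c\,e^{-A|v|^2}\le f(t,x,v)\le1-c .
\]
\end{theorem}

\begin{theorem}\label{th:exp}
Assume \eqref{eq:hyp} and \eqref{eq:pos}. There is a unique state $F$ of the form
\eqref{eq:FD} with the mass, momentum and energy of $f_0$, and there is
$\lambda>0$ such that
\[
\forall\,k\ge0,\ \exists\,C_k,\ \forall\,t\ge0,\qquad \|f(t)-F\|_k\le C_k\,e^{-\lambda t}.
\]
\end{theorem}

\Remarks
1. The datum may be discontinuous, may contain vacuum and saturated regions, and
may be arbitrarily cold. Every nonzero continuous datum satisfying
\eqref{eq:hyp} satisfies \eqref{eq:pos}.
\smallskip

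2. Some condition like \eqref{eq:pos} is needed, since the indicator of a disc in
$v$ is a stationary solution. If $f_0$ is an indicator function,
Theorems~\ref{th:lower} and~\ref{th:exp} apply from any later time at which
\eqref{eq:pos} holds.
\smallskip

3. The proof of Theorem~\ref{th:global} is quantitative. The constants in
Theorems~\ref{th:lower} and~\ref{th:exp} depend on $f_0$ and are not explicit,
because of a compactness argument and of a waiting time.
\smallskip

4. We claim nothing in dimension three. The following heuristic explains the
difference. A saturated cloud with speeds of order $V\gg1$, and with diameter
equal to its mean free path, has energy $V^2$ in our setting, but only $V^{-4}$
for hard spheres in dimension three.

\subsection{Methods of proof}

There are four ingredients.
\begin{enumerate}
\item A fast particle loses energy when it meets a slow one. Up to errors which
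are quadratic in the density of fast particles, Pauli blocking does not prevent
this (Lemma~\ref{lem:povzner}). Since $f\le1$, dispersion makes these errors
small in time average (Lemma~\ref{lem:disp}). This gives global existence.
\item Uniform bounds require that every fast particle does meet slow ones. We
prove a lower bound for the integral of the density along {\em every} line
(Proposition~\ref{prop:line}). It comes from an upheaval lemma for particles and
holes, and from the Duhamel formula, in which the attenuation is only controlled
on average over the characteristics.
\item With the upper bounds in hand, the spreading iteration of \cite{PW,Mo}
gives the Gaussian lower bound.
\item The two-sided bound turns the entropy dissipation into a coercive
quadratic form in $\log(f/(1-f))$, which yields convergence.
\end{enumerate}

Several other ideas are borrowed. Lemma~\ref{lem:povzner} is a variant of
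Povzner's inequality \cite{Po}. The proof of Lemma~\ref{lem:disp} combines the
$L^2$ averaging lemma \cite{GLPS} with a count of encounters in the spirit of
Bony \cite{Bo}. The combination of a gain--loss comparison with an interaction
estimate appears in one dimension in \cite{Zhu}. Trading a velocity integral for
a space integral in the Duhamel formula is standard \cite{Guo,DHWY}. The use of a
Gaussian lower bound in the entropy method follows \cite{DV}, the passage from
observability to decay follows \cite{Ha}, and the final splitting is that of
\cite{GMM}.

Section~\ref{sec:tools} contains estimates which do not involve solutions.
Sections~\ref{sec:global}, \ref{sec:lower} and~\ref{sec:exp} prove the three
theorems in order.

\subsection{Notation}

Integrals $\iint$ with no indication are in $dv_*\,d\omega$, and $\iiint$ are in
$dv\,dv_*\,d\omega$. In the frame $(\omega,\omega^\perp)$, a collision reads
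\[
v=(p,q),\quad v_*=(p_*,q_*),\quad v'=(p_*,q),\quad v'_*=(p,q_*).
\]
The measure $dv\,dv_*\,d\omega$ is invariant under the symmetries of this
rectangle. For fixed $v$ we write $v'=v+r\omega$ and $v'_*=v+s\omega^\perp$. Then
$dv_*=dr\,ds$, and
\begin{equation}\label{eq:polar}
\int_{\mathbb S^1}\int_\R\varphi(v+r\omega)\,dr\,d\omega=\frac1\pi\int_{\R^2}\frac{\varphi(w)}{|w-v|}\,dw .
\end{equation}
We have $Q(g)=(1-g)G[g]-gL[g]$ with
\[
G[g]=\iint g'g'_*(1-g_*),\qquad L[g]=\iint g_*(1-g')(1-g'_*).
\]
We also set $\Gamma(g,h)=\iint g'h'_*=\Gamma(h,g)$ and
$\Delta\varphi=\varphi'+\varphi'_*-\varphi-\varphi_*$. For a set
$A\subset\R^2$ we set
\[
\Lambda_A(v)=\iint{\bf 1}_A(v'){\bf 1}_A(v'_*){\bf 1}_A(v_*).
\]

For $g:\R^2\to[0,1]$, let $m_k=\int\jb v^kg\,dv$ and $\rho=m_0$. The letters $V,W$
run over $\{1,2,4,\dots\}$, and $\rho_V$ is the mass of $g$ in the shell
$\{V\le\jb v<2V\}$. With $\Pi=gg_*(1-g')(1-g'_*)$ and $\Pi'=g'g'_*(1-g)(1-g_*)$,
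the entropy and its dissipation are
\[
\sigma(g)=-\int\big[g\log g+(1-g)\log(1-g)\big]\,dv,\qquad
D(g)=\frac14\iiint(\Pi'-\Pi)\log\frac{\Pi'}{\Pi}.
\]
We shall use the elementary bounds
\begin{gather}
m_j\le C\,m_k^{\frac{j+2}{k+2}}\quad(0\le j\le k),\qquad
\sigma(g)\le C\int g^{3/4}dv\le C\,m_2^{3/4},\label{eq:pauli}\\
(\Pi'-\Pi)^2\le(\Pi'+\Pi)(\Pi'-\Pi)\log(\Pi'/\Pi).\label{eq:logmean}
\end{gather}
The first follows from $g\le1$ by cutting the integral at a suitable radius. For
a solution, all these quantities are functions of $(t,x)$, and we set
$M_k(t)=\int m_k\,dx$ and $E=M_2(0)$. The ball $B(0,R)$ is denoted by $B_R$.

\section{Functional toolbox}\label{sec:tools}

\subsection{Upper bounds on the collision operator}

\begin{lemma}\label{lem:gain}
Let $g,h\ge0$ be functions of $v$.
\begin{itemize}
\item[(i)] At every $v$,
\[
\Gamma(g,h)+\iint g'h_*\le C\big(\|g\|_{L^\infty}\|g\|_{L^1}\|h\|_{L^\infty}\|h\|_{L^1}\big)^{1/2}.
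\]
Moreover $\|\Gamma(g,g)\|_k\le C_k\|g\|_3\|g\|_k$ for $k\ge3$.
\item[(ii)] If $g,h\le1$ are integrable, then $L[g]\le\rho$, $G[g]\le2\rho$,
$G[g]\le C_j\jb v^{-j}m_{2j}$ for all $j\ge0$, and
\begin{equation}\label{eq:cont}
|G[g]-G[h]|+|L[g]-L[h]|\le C\,\|g+h\|_{L^1}^{1/2}\,\|g-h\|_{L^1}^{1/2}.
\end{equation}
In particular $G[g]$ and $L[g]$ are continuous in $v$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $Xg(\omega)=\int_\R g(v+r\omega)\,dr$, so that
$\Gamma(g,h)=\int Xg(\omega)Xh(\omega^\perp)\,d\omega$. By rearrangement,
$(Xg)^2\le4\|g\|_{L^\infty}\int|r|\,g(v+r\omega)\,dr$. Hence \eqref{eq:polar}
gives $\int(Xg)^2d\omega\le\frac4\pi\|g\|_{L^\infty}\|g\|_{L^1}$, and the bound on
$\Gamma$ follows with constant $4/\pi$.

In $\iint g'h_*$, the region $|r|\le\eta|v-v_*|$ contributes at most
$\eta\|g\|_{L^\infty}\|h\|_{L^1}$. Elsewhere $|s|\le|r|/\eta$, and
\eqref{eq:polar} gives at most $\eta^{-1}\|h\|_{L^\infty}\|g\|_{L^1}$. We optimize
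in $\eta$.

One of $\jb{v'},\jb{v'_*}$ is at least $\jb v/\sqrt2$. So
$\Gamma(g,g)(v)\le2\Gamma(\tilde g,g)(v)$, where $\tilde g$ is the restriction of
$g$ to $\{\jb\cdot\ge\jb v/\sqrt2\}$. The weighted bound in (i) follows from
$X\tilde g\le C\|g\|_k\jb v^{1-k}$ and $\int Xg\,d\omega\le C\|g\|_3\jb v^{-1}$.
The weighted bound in (ii) follows from (i) and
$\|\tilde g\|_{L^1}\le C\jb v^{-2j}m_{2j}$.

For \eqref{eq:cont} we replace one factor at a time and use (i). Continuity
follows because $G$ and $L$ commute with translations.
\end{proof}

The next lemma shows that Pauli blocking does not destroy the cooling of fast
particles.

\begin{lemma}\label{lem:povzner}
Let $0\le g\le1$ have finite moments of all orders. For $0<\var\le1/10$ let
$\rho^\var(v)=\int_{\jb w>\var\jb v}g(w)\,dw$. Then
\begin{equation}\label{eq:loss}
L[g](v)\ge\rho/3-\rho^\var(v).
\end{equation}
For $k>0$, $k\ne2$, there are $c_k,C_k>0$ such that
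\begin{equation}\label{eq:povzner}
\operatorname{sgn}(k-2)\int Q(g)\jb v^k\,dv\le-c_k\,\rho\,m_k+C_k\sum_VV^k\rho_V^2 .
\end{equation}
\end{lemma}

\begin{proof}
Let $\Omega_v$ be the set of $\omega$ for which $|p|,|q|\ge|v|/2$. It has measure
$1/3$. Let $L_\var(v)$ be the part of $L[g](v)$ where $\omega\in\Omega_v$ and
$\jb{v_*}\le\var\jb v$. We prove \eqref{eq:loss} for $L_\var$.

If $\jb v<1/\var$, then $\rho^\var=\rho$ and there is nothing to prove. Otherwise
we use $(1-g')(1-g'_*)\ge1-g'-g'_*$. The first term contributes
$(\rho-\rho^\var)/3$. In the second we have $\jb{v'}\ge|q|>\var\jb v$ and
$|v-v'|=|p-p_*|\ge\jb v/4$, while $s$ ranges over an interval of length at most
$2\var\jb v$. By $g_*\le1$ and \eqref{eq:polar}, this term is at most
$8\var\rho^\var/\pi$. The third is symmetric, and \eqref{eq:loss} follows.

For $\psi=\jb v^k$ we have $\int Q(g)\psi=\iiint_{|v_*|\le|v|}\Pi\,\Delta\psi$. Let
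$\alpha$ be the angle between $v$ and $\omega$. If $\jb{v_*}\le\var\jb v$, then
\[
\Delta\psi=\jb v^k\big(|\cos\alpha|^k+|\sin\alpha|^k-1+o(1)\big),
\]
uniformly as $\var\to0$. Thus
$\operatorname{sgn}(k-2)\Delta\psi\le\jb v^k(o(1)-c\,{\bf 1}_{\Omega_v})$, with
$c>0$ depending only on $k$. On the rest of the domain, $|\Delta\psi|\le C\jb v^k$.
Fixing $\var$ small, we bound the left side of \eqref{eq:povzner} by
\[
\int\jb v^kg\,\big(o(1)\rho-cL_\var+C\rho^\var\big)\,dv\le-\frac c4\,\rho\,m_k+C\int\jb v^kg\,\rho^\var\,dv .
\]
The last integral is at most
$C\sum_{V\le2W/\var}(V/W)^{k/2}(V^{k/2}\rho_V)(W^{k/2}\rho_W)$. Young's inequality
for sequences concludes the proof.
\end{proof}

\subsection{Spreading and upheaval}

The following is the spreading lemma of \cite{PW,Mo}, with the third velocity
also kept in the ball.

\begin{lemma}\label{lem:spread}
For $\bar v\in\R^2$, $\delta>0$ and $\xi\in(0,1)$,
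\[
\Lambda_{B(\bar v,\delta)}\ge\frac{\delta^2\xi^2}{4\pi}\,{\bf 1}_{B(\bar v,\sqrt2\,\delta(1-\xi))}.
\]
\end{lemma}

\begin{proof}
By translation and scaling, take $\bar v=0$ and $\delta=1$. Let
$|v|\le\sqrt2(1-\xi)$. If the angle between $v$ and $\omega$ is within $\xi/4$ of
$\pi/4$, then $|p|,|q|\le1-\xi/2$. If moreover $|p_*|,|q_*|<\sqrt\xi/2$, then
$v',v'_*,v_*\in B_1$. These $(v_*,\omega)$ form a set of measure at least
$\xi^2/(4\pi)$.
\end{proof}

The upheaval lemma has to create both particles and holes. The cubic part of $G$
does not damp oscillations in $v$, so we obtain compactness from the smallness of
the dissipation.

\begin{lem}\label{lem:up}
\end{lem}
\begin{lemma}\label{lem:upheaval}
For all $K,\kappa,R>0$ there are $\eta,c>0$ with the following property. If
$0\le g\le1$, $m_2(g)\le K$, $\sigma(g)\ge\kappa$ and $D(g)\le\eta$, then
$G[g]\ge c$ and $L[g]\ge c$ on $B_R$.
\end{lemma}

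\begin{proof}
Otherwise there is a sequence $g_n$ with $m_2\le K$, $\sigma\ge\kappa$,
$D(g_n)\to0$ and $\inf_{B_R}\min(G[g_n],L[g_n])\to0$. It is bounded and tight, so
we may assume that $g_n\rightharpoonup g$ in $L^1$. By \eqref{eq:logmean},
$\iiint|\Pi_n'-\Pi_n|\to0$.

\step{Step 1: Strong convergence}
Fix a frame $\omega$ and two rows $a=g_n(\cdot,q)$ and $b=g_n(\cdot,q_*)$. Let
$y_n(q)=\int a\,dp$ and $e_n(q,q_*)=\int|\Pi_n'-\Pi_n|\,dp\,dp_*$. With
$\tilde a=a(1-b)$ and $\tilde b=b(1-a)$, we have $\tilde a-\tilde b=a-b$ and
\[
\Pi_n-\Pi_n'=\tilde a(p)\tilde b(p_*)-\tilde b(p)\tilde a(p_*).
\]
When $a(p)>b(p)$ and $b(p_*)>a(p_*)$, this is at least $(a-b)(p)\,(b-a)(p_*)$.
Hence $\int(a-b)_+\int(a-b)_-\le e_n$, and therefore
\begin{equation}\label{eq:rows}
\|a-b\|_{L^1}\le|y_n(q)-y_n(q_*)|+2\,e_n(q,q_*)^{1/2}.
\end{equation}
Let $y$ be the marginal of $g$ corresponding to $y_n$. By the Fourier slice
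theorem,
\[
\int\|y_n-y\|_{L^2}^2\,d\omega=C\int_{\R^2}|\hat g_n-\hat g|^2\,\frac{d\zeta}{|\zeta|}\longrightarrow0,
\]
since $\hat g_n\to\hat g$ pointwise and $\hat g_n$ is bounded in
$L^\infty\cap L^2$. Along a subsequence, $y_n\to y$ in $L^2$ and $e_n\to0$ in $L^1$
for almost every $\omega$. Choose $\omega$ such that this holds for $\omega$ and
for $\omega^\perp$.

Let $A_\delta$ be the operator of averaging over $[q-\delta,q+\delta]$, and
$A^\perp_\delta$ its analogue in $p$. Averaging \eqref{eq:rows} in $q_*$ and using
tightness gives
$\lim_{\delta\to0}\limsup_n\|g_n-A_\delta g_n\|_{L^1}=0$, and likewise for
$A_\delta^\perp$. For fixed $\delta$, the sequence $A_\delta A^\perp_\delta g_n$
converges pointwise, hence in $L^1$. It follows that $g_n\to g$ in $L^1$ and,
along a subsequence, almost everywhere.

\step{Step 2: Spreading}
By Fatou's lemma $\Pi=\Pi'$ almost everywhere for $g$, so that $(1-g)G[g]=gL[g]$.
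The integrals $\int_{|v|>R'}g_n^{3/4}$ are uniformly small for large $R'$, so
$\sigma(g)\ge\kappa$. Thus $A=\{0<g<1\}$ has positive measure.

The set $U=\{G[g]>0,\ L[g]>0\}$ is open. It is contained in $A$ up to a null set,
and it contains $\{\Lambda_A>0\}$. It is not empty, because
\[
\int_A\Lambda_A\,dv=\int\Big(\int{\bf 1}_A(p,q){\bf 1}_A(p,q_*)\,dp\Big)^2dq\,dq_*\,d\omega>0 .
\]
By Lemma~\ref{lem:spread}, if $U$ contains $B(\bar v,\delta)$, then it contains
$B(\bar v,\sqrt2\delta)$. Hence $U=\R^2$, and $G[g],L[g]$ are bounded below on
$B_R$. This contradicts \eqref{eq:cont}.
\end{proof}

\subsection{Free transport}

For $\varphi\ge0$ on $\T^2$, $\tau>0$ and $1\le\ell<\infty$, we have
\begin{equation}\label{eq:mix}
\int_{\R^2}\jb v^{-3}\varphi(x-\tau v)\,dv\le C(1+\tau^{-2/\ell})\|\varphi\|_{L^\ell(\T^2)} .
\end{equation}
Indeed the periodization of $\tau^{-2}\jb{\cdot/\tau}^{-3}$ is bounded by
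$C(1+\tau^{-2})$. This is the case $\ell=1$, and H\"older's inequality gives the
others.

\begin{lemma}\label{lem:disp}
Let $V\ge1$, and let $g:\T^2\times\R^2\to[0,1]$ be supported in $\{|v|\le2V\}$,
with total mass $b$. Then $\varrho(t,x)=\int g(x-tv,v)\,dv$ satisfies
\[
\int_0^1\!\!\int_{\T^2}\varrho^2\,dx\,dt\le C\,V^{-1/8}\,b\,(1+V^{3/2}b).
\]
\end{lemma}

\begin{proof}
Let $\chi$ be a smooth probability density supported in $B_{1/4}$. For $N\ge1$ let
$\chi_N$ be the periodization of $N^2\chi(N\cdot)$. For $n\in\mathbb Z^2\setminus\{0\}$,
Plancherel's formula in the direction of $n$ and the Cauchy--Schwarz inequality
in the transverse direction give
\[
\int_\R|\hat\varrho(t,n)|^2\,dt\le\frac{4V}{|n|}\int|\hat g(n,v)|^2\,dv .
\]
Since $|1-\hat\chi(n/N)|\le C|n|/N$ and $\|g\|^2_{L^2}\le b$, we obtain
\[
\Big|\int_0^1\!\!\int\varrho\,(\varrho-\chi_N*\varrho)\,dx\,dt\Big|\le C\,Vb/N .
\]
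The remaining part is
\[
\int g(x,v)\,g(y,w)\int_0^1\chi_N\big(x-y+t(v-w)\big)\,dt\,dx\,dy\,dv\,dw .
\]
Let $\delta\le1$. For $|v-w|\le\delta$ we use $g(y,w)\le1$ and integrate in $y$,
which gives at most $\pi\delta^2b$. For $z=v-w$ with $|z|>\delta$, the segment meets
at most $C(1+|z|)$ of the discs supporting $\chi_N$, and it stays in each for a
time at most $1/(N|z|)$. The time integral is then at most $CN/\delta$. The total
is at most $Cb\,(V/N+\delta^2+Nb/\delta)$. We take $N=V^{5/4}$ and $\delta=V^{-1/8}$.
\end{proof}

Let $\mu(v)>0$ be a weight with Gaussian decay. Let $P$ be the orthogonal
projection of $L^2(\mu\,dv)$ onto the span of $1,v_1,v_2,|v|^2$, and let
$P_0u=P\int u\,dx$. If $\mu$ is a Gaussian, the spectral gap for Maxwell molecules
\cite{WU} states that
\begin{equation}\label{eq:gap}
\iiint\mu\mu_*(\Delta u)^2\ge c_\mu\|u-Pu\|^2_{L^2(\mu)} .
\end{equation}
(For the standard Gaussian in the plane, the form is diagonal on the complex
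Hermite polynomials $H_{j,n-j}$. Its eigenvalues are $4(1-2^{1-n}\binom nj)$ for
$n\ge1$.)

\begin{lemma}\label{lem:obs}
Let $U_tu=u(x-tv,v)$. In the norm of $L^2(\T^2\times\R^2,\mu\,dx\,dv)$,
\[
\|u-P_0u\|^2\le C_\mu\int_0^1\|(I-P)U_tu\|^2\,dt .
\]
\end{lemma}

\begin{proof}
We expand in Fourier series in $x$. For the zero mode there is equality with
constant $1$. For the others, it suffices to show that
$\sup_{n\ne0}\|K_n\|<1$, where
\[
K_n=\int_0^1e^{2\pi itn\cdot v}Pe^{-2\pi itn\cdot v}\,dt .
\]
The kernel of $K_n$ is that of $P$ multiplied by
$\int_0^1e^{2\pi itn\cdot(v-w)}dt$. By dominated convergence along sequences for
which $n/|n|$ converges, its Hilbert--Schmidt norm tends to $0$ as $|n|\to\infty$.
Each $K_n$ is compact, with $0\le K_n\le1$. If $\|K_n\|=1$, there is $\varphi\neq0$
such that $e^{-2\pi itn\cdot v}\varphi$ is a polynomial for all $t\in[0,1]$, which is
impossible.
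\end{proof}

\section{Proof of global existence}\label{sec:global}

\begin{definition}\label{def:sol}
A mild solution on $[0,T)$ is a Borel function $f$ with values in $[0,1]$ such that
$\|f(t)\|_3$ is locally bounded and, for every $(x,v)$, the function
$t\mapsto f(t,x+tv,v)$ is absolutely continuous with derivative $Q(f)(t,x+tv,v)$.
\end{definition}

Given $(t,x,v)$, write $\varphi^\sharp(s)=\varphi(s,x-(t-s)v,v)$. Since
$Q(f)=G-(G+L)f$, we have for $t_0\le t$
\begin{equation}\label{eq:duhamel}
f(t,x,v)=f^\sharp(t_0)\,e^{-\int_{t_0}^t(G+L)^\sharp}+\int_{t_0}^te^{-\int_s^t(G+L)^\sharp}G^\sharp(s)\,ds .
\end{equation}
The same formula holds with $(1-f,L)$ in place of $(f,G)$, the factor $G+L$ being
unchanged. Recall that $G+L\le3\rho$.

\begin{lemma}\label{lem:local}
Under \eqref{eq:hyp} there is a unique maximal mild solution, on $[0,T^*)$. All
the norms $\|f(t)\|_k$ are locally bounded, and $\|f(t)\|_3$ is unbounded if
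$T^*<+\infty$. Mass, momentum and energy are conserved, and
$S(t)=\int\sigma(f(t,x))\,dx$ satisfies
\begin{equation}\label{eq:H}
S(t_1)\ge S(t_0)+\int_{t_0}^{t_1}\!\!\int D(f)\,dx\,dt\qquad(t_0\le t_1).
\end{equation}
\end{lemma}

\begin{proof}
To $g$ with values in $[0,1]$ we associate the solution of
$(\partial_t+v\cdot\nabla_x)f=(1-f)G[g]-fL[g]$ with datum $f_0$. It has values in
$[0,1]$, and by Lemma~\ref{lem:gain}(i),
\[
\|f(t)\|_k\le\|f_0\|_k+C_k\int_0^t\|g\|_3\|g\|_k\,ds\qquad(k\ge3).
\]
If $\|g_1\|_3,\|g_2\|_3\le K$, the same lemma gives
\[
\|G[g_1]-G[g_2]\|_3+\|L[g_1]-L[g_2]\|_0\le C(K)\|g_1-g_2\|_3 .
\]
The map is thus a contraction for the norm $\sup_t\|\cdot\|_3$, on a time interval
depending only on $\|f_0\|_3$. The higher norms of the iterates are bounded by
Gronwall's argument. The conservation laws follow from Fubini's theorem.

For \eqref{eq:H} we multiply the equation by
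$\log\big((f+\var e^{-|v|^2})/(1-f+\var)\big)$. The dissipation becomes
$\frac14\iiint(\Pi'-\Pi)\log(\Pi'_\var/\Pi_\var)$, where $\Pi_\var$ is $\Pi$ with $f$ and
$1-f$ regularized in this way. By the decay of $f$, replacing $\Pi'-\Pi$ by
$\Pi'_\var-\Pi_\var$ costs $O(\var|\log\var|)$. We conclude by Fatou's lemma.
\end{proof}

For an interval $I=[t_0,t_1]\subset[0,T^*)$, let
$\Sigma_k(I)=\int_I\int\rho\,m_k\,dx\,dt$.

\begin{proposition}\label{prop:mom}
Let $|I|\le1$. Then
\begin{equation}\label{eq:114}
\int_I\int\rho^{11/4}\,dx\,dt\le C(E).
\end{equation}
For each $k>2$ there is $c_k>0$ such that, for every $\eta>0$,
\begin{equation}\label{eq:mom}
M_k(t_1)+c_k\,\Sigma_k(I)\le(1+\eta)M_k(t_0)+C(k,\eta,E).
\end{equation}
\end{proposition}

\begin{proof}
Constants may depend on $E$. Let $Z_k=M_k(t_0)+\Sigma_k(I)$.

\step{Step 1: Collisions between fast particles}
Define
\[
g(x,v)=\min\Big\{1,\ f(t_0,x,v)+\int_IG\big(s,x+(s-t_0)v,v\big)\,ds\Big\}.
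\]
Then $f(t,x,v)\le g(x-(t-t_0)v,v)$ for $t\in I$. Let $b_V$ be the total mass of $g$
in the shell $\{V\le\jb v<2V\}$. Since $\int\jb v^kG\,dv\le C_k\rho\,m_k$, we have
$\sum_VV^kb_V\le C_kZ_k$. Lemma~\ref{lem:disp} then gives
\[
\int_I\int\rho_V^2\,dx\,dt\le C\,V^{-1/8}\,b_V\,(1+Z_{3/2}).
\]
We use this for $V\ge V_0$. For $V<V_0$ we use $\rho^2\le Cm_2$, from
\eqref{eq:pauli}. Thus
\begin{equation}\label{eq:hothot}
\sum_VV^k\int_I\int\rho_V^2\,dx\,dt\le C_k\Big(|I|\,V_0^k+V_0^{-1/8}(1+Z_{3/2})Z_k\Big).
\end{equation}

\step{Step 2: The moment of order $3/2$}
We integrate \eqref{eq:povzner} with $k=3/2$ and use $M_{3/2}\le E$. For some
$C_0\ge E$ depending only on $E$,
\[
Z_{3/2}\le C_0\Big(1+|I|\,V_0^{3/2}+V_0^{-1/8}(1+Z_{3/2})Z_{3/2}\Big).
\]
Choose $V_0$ with $V_0^{1/8}\ge4C_0(1+4C_0)$, and suppose that $|I|\le V_0^{-3/2}$.
Then $Z_{3/2}\le4C_0$ implies $Z_{3/2}\le3C_0$. As $Z_{3/2}$ is continuous in $t_1$,
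and is at most $E$ for $t_1=t_0$, it stays below $3C_0$. Adding up such intervals,
we get $Z_{3/2}\le C(E)$ whenever $|I|\le1$. This contains \eqref{eq:114}, since
$\rho^{7/4}\le Cm_{3/2}$.

\step{Step 3: Higher moments}
For $k>2$, \eqref{eq:povzner} and \eqref{eq:hothot} now give
\[
M_k(t_1)+c_k\Sigma_k(I)\le M_k(t_0)+C_kV_0^k+C_kV_0^{-1/8}\big(M_k(t_0)+\Sigma_k(I)\big).
\]
Taking $V_0$ large gives \eqref{eq:mom}, with $c_k$ halved.
\end{proof}

\begin{proposition}\label{prop:point}
Assume that every $M_k$ is bounded on $[0,T^*)$. Assume also that
$\exp(-\frac13\int_s^t\rho^\sharp)\le\Theta(t-s)$ along all characteristics, where
$\Theta\le1$ is integrable on $[0,T^*)$. Then every $\|f(t)\|_k$ is bounded on
$[0,T^*)$.
\end{proposition}

\begin{proof}
By \eqref{eq:loss} and Lemma~\ref{lem:gain}(ii),
\[
(\partial_t+v\cdot\nabla_x)f+\tfrac13\rho f\le G+\rho^{1/10}(v)\le C_j\jb v^{-j}m_{2j},
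\]
where $\rho^{1/10}$ is the function $\rho^\var$ of Lemma~\ref{lem:povzner} for
$\var=1/10$. Hence
\begin{equation}\label{eq:point}
\jb v^jf(t,x,v)\le\|f_0\|_j+C_j\int_0^t\Theta(t-s)\,m_{2j}\big(s,x-(t-s)v\big)\,ds .
\end{equation}
We multiply by $\jb v^{-3}$, integrate in $v$, and apply \eqref{eq:mix} with
$\ell=4$. By \eqref{eq:pauli}, $\|m_{2j}\|_{L^4}^4\le CM_{8j+6}$. So $m_{j-3}$ is bounded
uniformly in $(t,x)$, for every $j\ge3$. Inserting this in \eqref{eq:point}
concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:global}]
If $T^*<+\infty$, all the moments are bounded on $[0,T^*)$ by \eqref{eq:mom}.
Proposition~\ref{prop:point} with $\Theta=1$ then contradicts
Lemma~\ref{lem:local}.
\end{proof}

\section{Proof of the lower bounds}\label{sec:lower}

From now on we assume \eqref{eq:pos}, and constants may depend on the solution.
By \eqref{eq:H} and \eqref{eq:pauli},
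\begin{equation}\label{eq:entropy}
S(t)\ge S(0)>0,\qquad\int_0^{\infty}\!\!\int D(f)\,dx\,dt<+\infty .
\end{equation}
The first lower bound is proved with no pointwise control of the density.

\begin{proposition}\label{prop:line}
There are $T_1,c>0$ such that
\[
\forall\,t_0\ge T_1,\ \forall\,x_0\in\T^2,\ \forall\,w\in\R^2,\qquad
\int_{t_0}^{t_0+1}\rho(t,x_0+tw)\,dt\ge c .
\]
\end{proposition}

\begin{proof}
Let $\kappa=S(0)/4$. By \eqref{eq:pauli}, the set $\{x:m_2>K\}$ contributes at most
$CEK^{-1/4}$ to $S(t)$. We fix $K$ so that this is at most $\kappa$. The set
$\{x:\sigma<\kappa\}$ also contributes at most $\kappa$, and $\sigma\le CK^{3/4}$ where
$m_2\le K$. So there is $a>0$ such that, at each time, the set
$\{x:m_2\le K,\ \sigma\ge\kappa\}$ has measure at least $2a$.

Let $\eta$ be given by Lemma~\ref{lem:upheaval} with $R=1$, and let
\[
\mathcal G=\{(s,y):m_2\le K,\ \sigma\ge\kappa,\ D\le\eta\}.
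\]
By \eqref{eq:entropy} there is $T_1\ge2$ such that $\mathcal G\cap([t-2,t-1]\times\T^2)$
has measure at least $a$ for all $t\ge T_1$. Define
\[
\vartheta(t,x,v)=\int_{t-2}^{t-1}{\bf 1}_{\mathcal G}\big(s,x-(t-s)v\big)\,ds,\qquad
\tau(t,x,v)=\int_0^2\rho(t-s,x-sv)\,ds .
\]
For $1\le t-s\le2$, the map $v\mapsto x-(t-s)v$ sends $B_1$ onto $\T^2$, with Jacobian
at most $4$. Together with \eqref{eq:duhamel} for $f$ and for $1-f$, this gives, for
$t\ge T_1$ and every $x$,
\begin{equation}\label{eq:first}
\min(f,1-f)\ge c\,e^{-3\tau}\vartheta\quad\text{for }v\in B_1,\qquad
\int_{B_1}\vartheta\,dv\ge\frac a4 .
\end{equation}

We now put $x=x_0+tw$. By \eqref{eq:mix} with $\ell=11/4$ and by \eqref{eq:114},
\[
\int_{t_0}^{t_0+1}\!\!\int_{B_1}\tau\,dv\,dt\le
C\int_0^2(1+s^{-8/11})\int_{t_0}^{t_0+1}\|\rho(t-s)\|_{L^{11/4}}\,dt\,ds\le C_1,
\]
where $C_1$ depends only on $E$. Hence $\tau\le8C_1/a$ outside a set of $(t,v)$ of
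measure at most $a/8$. Since $\vartheta\le1$, integrating \eqref{eq:first} gives
\[
\int_{t_0}^{t_0+1}\rho(t,x_0+tw)\,dt\ge c\,e^{-24C_1/a}\,a/8 .\qedhere
\]
\end{proof}

\begin{corollary}\label{cor:unif}
For every $k$, $\sup_{t\ge0}\|f(t)\|_k<+\infty$.
\end{corollary}

\begin{proof}
Let $t_0\ge T_1$ and $I=[t_0,t_0+1]$. Since $L\le\rho$, along any characteristic
$f^\sharp(s)\ge f^\sharp(t_0)\exp(-\int_{t_0}^s\rho^\sharp)$. By
Proposition~\ref{prop:line},
\[
\int_I\rho^\sharp f^\sharp\,ds\ge f^\sharp(t_0)\Big(1-e^{-\int_I\rho^\sharp}\Big)\ge c'f^\sharp(t_0).
\]
Therefore $\Sigma_k(I)\ge c'M_k(t_0)$. For $k>2$ we take $\eta=c_kc'/2$ in
\eqref{eq:mom} and obtain $M_k(t_0+1)\le(1-\eta)M_k(t_0)+C$. All the moments are thus
bounded on $[0,+\infty)$. By Proposition~\ref{prop:line} again,
Proposition~\ref{prop:point} applies with $\Theta(s)=\min(1,Ce^{-cs})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:lower}]
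The upper bounds are Corollary~\ref{cor:unif}. In particular $G+L$, $\tau$ and $m_2$
are bounded, and there is $R\ge1$ such that $f\le1/2$ for $|v|\ge R$.

\step{Step 1: Initialization}
We have $\sigma(f)\ge\int\min(f,1-f)\,dv$. So \eqref{eq:first} now bounds the local
entropy from below at {\em every} $(t,x)$ with $t\ge T_1$. By
Lemma~\ref{lem:upheaval}, there is $\eta_1>0$ such that $G,L\ge c$ on $B_R$ at every
point of $\mathcal G_1=\{(s,y):s\ge T_1,\ D\le\eta_1\}$.

Define $\vartheta_1$ like $\vartheta$, with $\mathcal G_1$ in place of $\mathcal G$. By
\eqref{eq:duhamel}, $\min(f,1-f)\ge c_1>0$ on the set
\[
A=A(t,x)=\{v\in B_R:\vartheta_1\ge1/2\}.
\]
By \eqref{eq:entropy} and \eqref{eq:mix}, $\int_{B_R}(1-\vartheta_1)\,dv\to0$ as
$t\to\infty$, uniformly in $x$. The same is then true of $|B_R\setminus A|$.
Lemma~\ref{lem:gain}(i) gives
\[
\min(G,L)\ge c_1^3\,\Lambda_A\ge c_1^3\Big(\Lambda_{B_R}-CR\,|B_R\setminus A|^{1/2}\Big),
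\]
and $\Lambda_{B_R}$ is bounded below on $B_R$ by Lemma~\ref{lem:spread}. So for large
$t$ and every $x$, both $G$ and $L$ are bounded below on $B_R$. One more use of
\eqref{eq:duhamel} gives $t_0,a_0>0$ such that, for $t\ge t_0$ and every $x$,
\[
f\ge a_0\ \text{ on }B_R,\qquad 1-f\ge a_0\ \text{ on }\R^2 .
\]

\step{Step 2: Induction}
Let $\delta_0=R$ and
\[
\xi_n=4^{-n-1},\qquad\delta_{n+1}=\sqrt2\,\delta_n(1-\xi_n),\qquad t_{n+1}=t_n+2^{-n}.
\]
Then $\delta_n\ge\frac23\,2^{n/2}$ and $t_n\le t_0+2$. Suppose that $f\ge a_n$ on
$B_{\delta_n}$ for all $x$ and all $t\ge t_n$. By Lemma~\ref{lem:spread},
\[
G\ge a_0\,a_n^2\,\Lambda_{B_{\delta_n}}\ge c\,\xi_n^2\,a_n^2\quad\text{on }B_{\delta_{n+1}} .
\]
We apply \eqref{eq:duhamel} on a time interval of length $2^{-n}$. This gives
$f\ge a_{n+1}:=c\,32^{-n}a_n^2$ on $B_{\delta_{n+1}}$ for $t\ge t_{n+1}$.

The increments of $2^{-n}\log a_n$ are summable, so $a_n\ge\alpha^{2^n}$ for some
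$\alpha\in(0,1)$. Given $v$, we take the least $n$ with $\frac23\,2^{n/2}>|v|$ and
obtain $f\ge c\,e^{-A|v|^2}$ for $t\ge t_0+2$.
\end{proof}

\section{Application to the trend to equilibrium}\label{sec:exp}

\subsection{Convergence}

\begin{proposition}\label{prop:conv}
There is a unique state $F$ of the form \eqref{eq:FD} with the mass, momentum and
energy of $f_0$, and $f(t)\to F$ in $L^1(\T^2\times\R^2)$.
\end{proposition}

\begin{proof}
For $t\ge T$ let $u=\log(f/(1-f))$, and let $\mu=e^{-2A|v|^2}$, with $T,A$ from
Theorem~\ref{th:lower}. Norms are those of $L^2(\mu\,dx\,dv)$. By that theorem,
\[
|u|\le C\jb v^2,\qquad\min(\Pi,\Pi')\ge c\,\mu\mu_*,\qquad\mu\le Cf^2(1-f)^2 .
\]
Since $\log(\Pi'/\Pi)=\Delta u$, we have
$(\Pi'-\Pi)\log(\Pi'/\Pi)\ge\min(\Pi,\Pi')(\Delta u)^2$. So \eqref{eq:gap} gives
\[
\|(I-P)u(t)\|^2\le C\int D(f)\,dx .
\]
Next, \eqref{eq:logmean} and $\iint(\Pi+\Pi')\le3\rho\le C$ give
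$\int Q(f)^2dv\le CD(f)$. As $(\partial_t+v\cdot\nabla_x)u=Q(f)/(f(1-f))$, we obtain for
$0\le s\le1$
\[
\|u(t+s)-U_su(t)\|^2\le C\int_t^{t+1}\!\!\int D(f).
\]
Lemma~\ref{lem:obs} and \eqref{eq:entropy} now yield
\[
\|u(t)-P_0u(t)\|^2\le C\int_t^{t+1}\!\!\int D(f)\longrightarrow0 .
\]

The functions $P_0u(t)$ stay in a bounded subset of a four-dimensional space. Any
sequence $t_n\to\infty$ therefore has a subsequence along which $u(t_n)$ converges
almost everywhere to some $u_\infty=\alpha_0+\alpha_1\cdot v+\alpha_2|v|^2$. By
Corollary~\ref{cor:unif} and dominated convergence, $f(t_n)$ converges in $L^1$ to
$F=(1+e^{-u_\infty})^{-1}$, which has the mass, momentum and energy of $f_0$.
Integrability forces $\alpha_2<0$.

If two such states $F_1,F_2$ have the same mass, momentum and energy, then
$\int(F_1-F_2)(u_1-u_2)\,dv=0$. The integrand is nonnegative, so $F_1=F_2$. Thus the
limit does not depend on the subsequence.
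\end{proof}

Let $h=f-F$ and $\nu=G[F]+L[F]$. The function $\nu$ is bounded, continuous and
positive. By \eqref{eq:loss}, $\nu_0=\inf\nu>0$.

\begin{lemma}\label{lem:sup}
For every $k$, $\|h(t)\|_k\to0$. If $\|h(t)\|_{L^1}$ decays exponentially, then so does
$\|h(t)\|_k$, with a rate independent of $k$.
\end{lemma}

\begin{proof}
We have
\[
(\partial_t+v\cdot\nabla_x+\nu)h=(1-f)(G[f]-G[F])-f\,(L[f]-L[F]).
\]
Let $\varphi(t,x)=(\int|h|\,dv)^{1/2}$. By \eqref{eq:cont},
\begin{equation}\label{eq:hsup}
|h(t,x,v)|\le e^{-\nu_0t}+C\int_0^te^{-\nu_0(t-s)}\varphi\big(s,x-(t-s)v\big)\,ds .
\end{equation}
Corollary~\ref{cor:unif} gives $\varphi^4\le C\int\jb v^{-3}|h|\,dv$. Using \eqref{eq:mix}
with $\ell=4$, we get
\[
\sup_x\varphi(t,x)^4\le Ce^{-\nu_0t}+C\int_0^te^{-\nu_0(t-s)}\big(1+(t-s)^{-1/2}\big)\|h(s)\|_{L^1}^{1/4}\,ds .
\]
Inserting this in \eqref{eq:hsup} proves both claims for $k=0$. The general case
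follows from $\|h\|_k^2\le\|h\|_0\|h\|_{2k}$.
\end{proof}

\subsection{Exponential rate}

\begin{proof}[Proof of Theorem~\ref{th:exp}]
By Lemma~\ref{lem:sup} it suffices to prove exponential decay of the norm
$\|h\|=\|\jb v^kh\|_{L^2(\T^2\times\R^2)}$ for one $k\ge4$.

The quartic terms in $Q$ cancel, so that
\[
Q(f)=\iint\big[f'f'_*(1-f-f_*)-ff_*(1-f'-f'_*)\big].
\]
We write $Q(F+h)=\mathcal Lh+N(h)$, where $\mathcal L=-\nu+\mathcal K$ is the linear
part. Expanding, and using $F'F'_*\le CF$, we find
\begin{align*}
|\mathcal Kh|&\le2\Gamma(|h|,F)+CF\|h\|_{L^1_v}+2F\iint F_*|h'|,\\
|N(h)|&\le\Gamma(|h|,|h|)+|h|\,\|h\|_{L^1_v}+C\|h\|_0\big(\Gamma(|h|,F)+|h|+F\|h\|_{L^1_v}\big).
\end{align*}

\step{Step 1: Estimates with polynomial weight}
We claim that $k$ and $R$ can be chosen so that $\mathcal K$ is bounded for
$\|\cdot\|$, and
\begin{equation}\label{eq:split}
\|{\bf 1}_{|v|\ge R}\mathcal Kh\|\le\frac{\nu_0}2\|h\|,\qquad\|N(h)\|\le C\|h\|_{2k}\|h\| .
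\end{equation}
For $g\ge0$, the Cauchy--Schwarz inequality and Lemma~\ref{lem:gain}(i) give
\[
\Gamma(|h|,g)^2\le\Gamma(\jb\cdot^{-3},g)\,\Gamma(\jb\cdot^3h^2,g)\le C\|g\|_3\jb v^{-3}\,\Gamma(\jb\cdot^3h^2,g).
\]
Exchanging primed and unprimed velocities, we obtain, with $C$ independent of $k$,
\[
\int_{|v|\ge R}\jb v^{2k}\Gamma(|h|,g)^2\,dv\le C\|g\|_3\,\sup_vJ(v)\int\jb v^{2k}h^2\,dv,
\]
where
\[
J(v)=\iint g_*\,\frac{\jb{v'}^{2k-3}}{\jb v^{2k-3}}\,{\bf 1}_{|v'|\ge R}.
\]
For $R=0$ we have $J\le C_k\|g\|_{2k}$. This gives the bound on $N(h)$.

Now take $g=F$, and let $\alpha$ be the angle between $v$ and $\omega$. Since
$\jb{v'}\le\jb v|\sin\alpha|+\jb{v_*}$, the upper limit of $J$ as $|v|\to\infty$ is at
most $\|F\|_{L^1}\int|\sin\alpha|^{2k-3}d\omega$, uniformly in $R$. This is small for
large $k$. On bounded sets of $v$, $J\to0$ uniformly as $R\to\infty$. Hence $\sup J$ is
as small as we wish if we choose $k$, and then $R$, large.

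The second term in the bound on $\mathcal Kh$ is handled by the decay of $F$. For the
third,
\[
\int_{|v|\ge R}\jb v^{2k}F^2\Big(\iint F_*|h'|\Big)^2dv\le C\sup_{|v|\ge R}\big(\jb v^{2k}F\big)\int h^2\,\Gamma(F,F)\,dv .
\]
This proves the claim.

\step{Step 2: Estimates with Gaussian weight}
Let $\mu=F(1-F)$ and $\mathcal H=L^2(\mu^{-1}dx\,dv)$. We identify $h\in\mathcal H$ with
$\phi=h/\mu\in L^2(\mu\,dx\,dv)$, and transfer $P$ and $P_0$ accordingly. Then
$\mathcal Lh=\iint\Pi_F\,\Delta\phi$, where $\Pi_F=FF_*(1-F')(1-F'_*)$. With $\mathcal M$
the Gaussian $F/(1-F)$, the weights $\Pi_F$ and $\mu$ are comparable to
$\mathcal M\mathcal M_*$ and $\mathcal M$. Thus $\mathcal L$ is bounded and self-adjoint on
$\mathcal H$, with $\mathcal LP=0$, and by \eqref{eq:gap}
\[
-\langle\mathcal Lh,h\rangle_{\mathcal H}=\frac14\int\!\!\iiint\Pi_F(\Delta\phi)^2\,dx\ge c\,\|(I-P)h\|_{\mathcal H}^2 .
\]
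Let $\mathcal S_t$ be the contraction semigroup generated by
$\mathcal L-v\cdot\nabla_x$. It commutes with $P_0$. For $0\le t\le1$, Duhamel's formula
gives
\[
\|\mathcal S_tg-U_tg\|_{\mathcal H}\le C\int_0^1\|(I-P)\mathcal S_sg\|_{\mathcal H}\,ds .
\]
If $P_0g=0$, Lemma~\ref{lem:obs} therefore yields
\[
\|g\|_{\mathcal H}^2\le C\int_0^1\|(I-P)\mathcal S_sg\|^2_{\mathcal H}\,ds\le C\big(\|g\|_{\mathcal H}^2-\|\mathcal S_1g\|_{\mathcal H}^2\big).
\]
Hence $\|\mathcal S_t(I-P_0)\|_{\mathcal H\to\mathcal H}\le Ce^{-\lambda_0t}$ for some
$\lambda_0>0$.

\step{Step 3: Conclusion}
Fix $t_0$ and let $\var=\sup_{t\ge t_0}\|h(t)\|_{2k}$. For $t\ge t_0$ we solve the linear
equations
\begin{align*}
(\partial_t+v\cdot\nabla_x+\nu)h_1&={\bf 1}_{|v|\ge R}\mathcal Kh_1+N(h),&h_1(t_0)&=h(t_0),\\
(\partial_t+v\cdot\nabla_x)h_2&=\mathcal Lh_2+{\bf 1}_{|v|<R}\mathcal Kh_1,&h_2(t_0)&=0,
\end{align*}
the first for the norm $\|\cdot\|$ and the second in $\mathcal H$. Since $\mathcal K$ is
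bounded for $\|\cdot\|$, uniqueness gives $h=h_1+h_2$. By \eqref{eq:split},
\[
\|h_1(t)\|\le e^{-\nu_0(t-t_0)/2}\|h(t_0)\|+C\var\int_{t_0}^te^{-\nu_0(t-s)/2}\|h(s)\|\,ds .
\]
The mass, momentum and energy of $h_2$ are opposite to those of $h_1$, so
$\|P_0h_2\|_{\mathcal H}\le C\|h_1\|$. The source term in the second equation has norm at
most $C\|h_1\|$ in $\mathcal H$. Step~2 gives
\[
\|h_2(t)\|\le C\|h_2(t)\|_{\mathcal H}\le C\|h_1(t)\|+C\int_{t_0}^te^{-\lambda_0(t-s)}\|h_1(s)\|\,ds .
\]
For $0<\lambda<\min(\nu_0/2,\lambda_0)$, the finite quantity
$Y(t)=\sup_{t_0\le s\le t}e^{\lambda(s-t_0)}\|h(s)\|$ thus satisfies
\[
Y(t)\le C\|h(t_0)\|+C\var\,Y(t),
\]
with $C$ independent of $t_0$ and $t$. By Lemma~\ref{lem:sup} we can choose $t_0$ such
that $C\var\le1/2$. Then $Y$ is bounded, and the proof is complete.
\end{proof}

\end{document}
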